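\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\bnd}{\mathrm{bnd}}
\newcommand{\Ph}{\widehat{P}}
\newcommand{\Eh}{\widehat{E}}
\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{prop}{Proposition}
\newtheorem{hypo}{Hypothesis}
\newtheorem{remark}{Remark}

\begin{document}
\title{The Poisson boundary of a directionally transient\\ random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a random walk in an i.i.d.\ elliptic environment on $\Z^d$ is transient in some direction, then almost every environment carries only constant bounded harmonic functions. The dimension is arbitrary, and neither uniform ellipticity nor ballisticity is assumed. The proof rests on a criterion, valid on any finitely generated group, that identifies the quenched Poisson boundary from an entropy estimate under the annealed law. For ballistic walks, it shows that this boundary is generated by the boundary point of the ordinary random walk formed by the regeneration points. We apply the criterion to groups of polynomial growth and to lamplighter groups.
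\end{abstract}

\section{Introduction}

The bounded harmonic functions of a Markov chain describe the choices that the chain makes once and for all, and its Poisson boundary is the space of these choices. For an irreducible random walk on $\Z^d$ there is no such choice: by the theorem of Blackwell and Choquet--Deny, every bounded harmonic function is constant. It is a basic question whether this Liouville property survives when the transition probabilities are drawn independently at each site. The directional zero--one law is the special case concerning one harmonic function, the probability of escaping in a given direction. It was proved in the plane in \cite{ZM}, and only recently in higher dimensions, under uniform ellipticity \cite{OA1}.

\medskip
The usual tool is the entropy theory of \cite{Der,KV}. It extends to random environments for which the environment seen from the particle has an invariant probability measure equivalent to the static one \cite{K90,BDKY}. Liouville theorems are also known for balanced environments \cite{BCDG} and for small isotropic perturbations of Brownian motion \cite{Feh}. For walks with a drift, an equivalent invariant measure was constructed in \cite{BCR} when $d\geq4$, under uniform ellipticity and a polynomial ballisticity condition, and the Liouville property follows in that case. The other close result is due to Rassoul-Agha \cite{RA}. Under Kalikow's condition, he used absolute continuity on half-spaces to treat harmonic functions of the form $x\mapsto f(T_x\omega)$, where $T_x$ is the translation of the environment. A general bounded harmonic function need not have this form. As far as we know, the question was open in dimension three even for uniformly elliptic walks whose local drifts all point into a fixed half-space.

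\medskip
We answer it for all directionally transient walks. With the notation of Sect.~\ref{sec.background}, our first result is the following.

\begin{theoA}[Theorem \ref{theo.poly} and Proposition \ref{prop.coupling} below]
Consider a nearest-neighbour random walk in an i.i.d.\ environment on $\Z^d$, $d\geq1$, with almost surely positive transition probabilities. Suppose that $\ell(X_n)\to+\infty$ almost surely, for some linear form $\ell$. Then for almost every environment $\omega$, every bounded $\omega$-harmonic function is constant. Moreover, for all $x,y$ at even distance,
\[
\lim_{n\to\infty}\big\|P_x^\omega(X_n\in\cdot)-P_y^\omega(X_n\in\cdot)\big\|_{TV}=0 .
\]
\end{theoA}

On other groups the boundary need not be trivial, but it is still governed by a walk without disorder.

\begin{theoB}[Theorem \ref{theo.mu} below]
Let $\Gamma$ be a finitely generated group and $\ell:\Gamma\to\R$ a homomorphism. Consider a walk in an i.i.d.\ elliptic environment on a Cayley graph of $\Gamma$ such that $\ell(X_n)\to+\infty$ almost surely. Let $\mu$ be the annealed law of the increment between two successive regeneration points. Suppose that $\mu$ has finite entropy, which holds whenever $\liminf \ell(X_n)/n>0$ almost surely. Then, for almost every environment, the quenched invariant sigma field is generated by the limit of the regeneration points in the Poisson boundary of $(\Gamma,\mu)$. The walk is almost surely Liouville if and only if the asymptotic entropy of $\mu$ vanishes.
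\end{theoB}

We do not treat walks that are transient in no direction. For them the method gives no information, so the Liouville question for an arbitrary i.i.d.\ environment on $\Z^d$ is not settled here.

\medskip
The proof combines the regeneration times of Sznitman and Zerner \cite{SZ} with the conditional entropy method of Kaimanovich \cite{K00}. We run the entropy argument for the walk confined to a half-space, where stationarity is exact, and then glue the different half-spaces together. No invariant measure equivalent to the law of the whole environment is needed.

\medskip
Section \ref{sec.frame} introduces the model, states the hypotheses and shows by examples what fails without them. Section \ref{sec.proof} treats first the confined walk (Theorem \ref{theo.half}), then the original walk (Theorem \ref{theo.full}), and finally the comparison with $(\Gamma,\mu)$ (Theorem \ref{theo.mu}). In Sect.~\ref{sec.poly} we prove Theorem A, whose first assertion holds on all groups of polynomial growth. In Sect.~\ref{sec.lamp} we determine the boundary on lamplighter groups.

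\section{The framework}\label{sec.frame}

\subsection{Algebraic and probabilistic background}\label{sec.background}

Let $\Gamma$ be a group with identity $e$, finite symmetric generating set $S$ and word length $|\cdot|$. An environment is a family $\omega=(\omega_x)_{x\in\Gamma}$ of probability vectors on $S$. The quenched law $P_x^\omega$ is the law of the Markov chain $X=(X_n)_{n\geq0}$ that starts at $x$ and moves from $z$ to $zs$ with probability $\omega_z(s)$. The environment has law $\mathbb P$, and $P_x=\mathbb P(d\omega)P_x^\omega(dX)$ is the annealed law of the pair $(\omega,X)$.

Let $\theta$ be the shift on $\Gamma^{\N}$, and let $\Inv$ be the sigma field of Borel sets $A$ with $\theta^{-1}A=A$. A function $h$ is $\omega$-harmonic if $h(x)=\sum_s\omega_x(s)h(xs)$ for all $x$. For fixed $\omega$, bounded harmonic functions $h$ and bounded invariant random variables $Z$ correspond through
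\begin{equation}\label{eq.corr}
h(x)=E_x^\omega[Z],\qquad Z=\lim_{n\to\infty}h(X_n)\quad P_x^\omega\text{-a.s. for every }x .
\end{equation}

Fix a non-zero homomorphism $\ell:\Gamma\to\R$. Put $L=\max_{s\in S}\ell(s)>0$ and choose $s_0\in S$ with $\ell(s_0)=L$. Write
\[
\Gamma^+=\{g:\ell(g)\geq0\},\qquad D=\{\ell(X_n)\geq\ell(X_0)\text{ for all }n\}.
\]
A time $n\geq1$ is a \emph{record} if $\ell(X_m)<\ell(X_n)$ for all $m<n$. It is a \emph{regeneration time} if in addition $\theta^nX\in D$. We denote the regeneration times by $\tau_1<\tau_2<\dots$, and we set $\tau_0=0$ and $Y_k=X_{\tau_k}$.

Let $\mathcal R$ be the set of sequences along which $\ell$ tends to $+\infty$ and which have infinitely many regeneration times. This set is invariant under the shift and under left translations. For $X\in\mathcal R$, the regeneration points of $X$ and of $\theta X$ are the same, up to finitely many. A \emph{boundary map} is a Borel map $b$ from $\mathcal R$ to a standard Borel $\Gamma$-space such that
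\[
b(\theta X)=b(X),\qquad b(gX)=g\,b(X)\quad(g\in\Gamma).
\]
A map to a one-point space is allowed. Finally, $H$ denotes Shannon entropy and $I$ mutual information. We shall use the elementary bound
\begin{equation}\label{eq.gibbs}
H(\xi)\leq E[-\log q(\xi)],
\end{equation}
valid for a discrete random variable $\xi$ and any probability vector $q$.

\subsection{Independence, transience and entropy conditions}

\begin{hypo}[Independence and ellipticity]\label{h.iid}
The vectors $\omega_x$, $x\in\Gamma$, are i.i.d., and almost surely $\omega_x(s)>0$ for all $s\in S$.
\end{hypo}

\begin{hypo}[Directional transience]\label{h.trans}
We have $\ell(X_n)\to+\infty$, $P_e$-almost surely.
\end{hypo}

By translation invariance, Hypothesis \ref{h.trans} then holds under every $P_x$. The third hypothesis refers to the renewal structure of \cite{SZ}. We recall its proof, because we work on a general group and need to keep track of the environment. Put
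\[
\omega^{(k)}=(\omega_{Y_kg})_{g\in\Gamma^+},\qquad X^{(k)}=Y_k^{-1}\,\theta^{\tau_k}X .
\]

\begin{lemma}\label{lem.renewal}
Assume Hypotheses \ref{h.iid} and \ref{h.trans}. Then $\delta:=P_e(D)>0$ and $P_x(\mathcal R)=1$. Let $\Ph=P_e(\cdot\mid D)$. For $k\geq1$, the following holds under $P_x$ and under $\Ph$.
\begin{enumerate}
\item Given $\omega$ and $(X_n)_{n\leq\tau_k}$, the path $\theta^{\tau_k}X$ has law $P^\omega_{Y_k}(\cdot\mid D)$. In particular, the conditional law of $X^{(k)}$ depends only on $\omega^{(k)}$.
\item The pair $(\omega^{(k)},X^{(k)})$ is independent of $(X_n)_{n\leq\tau_k}$. Its law is that of $(\omega^{(0)},X)$ under $\Ph$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely $\ell(X_n)$ attains its minimum. By the Markov property there is therefore a site $z$ with $P_z(D)>0$, and so $\delta>0$.

Let $\gamma$ be a path of length $m$ from $x$ to $z$ for which $m$ is a record, and let $[\gamma]$ be the event that $X$ begins with $\gamma$. For bounded measurable $f$,
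\begin{equation}\label{eq.split}
E_x^\omega\big[\ind_{[\gamma]}\,(\ind_Df)(\theta^mX)\big]=P_x^\omega([\gamma])\;E_z^\omega[\ind_Df].
\end{equation}
The first factor on the right depends only on sites outside $z\Gamma^+$, and the second only on sites in $z\Gamma^+$. Thus, under $P_x$ and given the path up to a record, this record is a regeneration time with probability $\delta$. There are infinitely many records. L\'evy's zero--one law then shows that, for each $j$, there is almost surely a regeneration time after $j$.

On $[\gamma]\cap\theta^{-m}D$, the regeneration times up to $m$ and the occurrence of $D$ are determined by $\gamma$. Hence the event $\{(X_n)_{n\leq\tau_k}=\gamma\}$ is either empty or equal to $[\gamma]\cap\theta^{-m}D$. The first assertion now follows from \eqref{eq.split}. For the second, let $f$ depend also on the environment in $z\Gamma^+$, and integrate \eqref{eq.split} using independence.
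\end{proof}

Let $\mu$ be the law of $Y_1$ under $\Ph$. By Lemma \ref{lem.renewal}, $(Y_k)_{k\geq0}$ is under $\Ph$ a random walk on $\Gamma$ with step law $\mu$, and so is $(Y_k)_{k\geq1}$ under $P_x$. Unless stated otherwise, entropies are computed under $\Ph$.

\begin{hypo}[Entropy condition]\label{h.ent}
The boundary map $b$ satisfies $H(Y_1\mid b)<\infty$ and $H(Y_n\mid b)=o(n)$.
\end{hypo}

This condition involves only the annealed law of the path.

\subsection{Comments on the assumptions}

\subsubsection{On independence and ellipticity}

Neither half of Hypothesis \ref{h.iid} can be dropped from Theorem A. The following example uses the device, found in \cite{ZM}, of attaching the walk to a spanning forest.

Let $d\geq4$, and draw at each $x\in\Z^d$ an independent uniform arrow $v(x)\in\{e_1,\dots,e_d\}$. Following the arrows from a site defines a ray. Two rays with the same initial coordinate sum are independent walks until they meet. The difference of two such independent walks is a transient walk of dimension $d-1$. By ergodicity, there are almost surely two disjoint rays $R$ and $R'$. So the i.i.d.\ environment in which the walk always follows the arrow is not Liouville.

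To make the example elliptic, let $M(x)\geq1$ be the number of sites whose ray contains $x$. The number of such sites $k$ levels below $x$ is an integer-valued non-negative martingale in $k$. As long as it is positive, it changes at each step with probability at least $1/d$. Indeed, some site of the next level has one possible arrow into the current finite set and one out of it. Hence the martingale is eventually zero, and $M(x)<\infty$.

Give the step $v(x)$ probability $1-2^{-M(x)-1}$, and share the rest equally among the other steps. Since $M$ increases strictly along rays, the walk from $x$ follows its ray forever with probability at least $1-2^{-M(x)}\geq1/2$. It therefore ends up following a ray almost surely, and is directionally transient. This environment is elliptic and a factor of i.i.d. The probability of ending up on $R$ is a bounded harmonic function that tends to $1$ along $R$ and to $0$ along $R'$.

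\subsubsection{On the transience condition}

For uniformly elliptic nearest-neighbour walks on $\Z^d$, $d\geq2$, Hypothesis \ref{h.trans} holds as soon as $\ell(X_n)\to+\infty$ with positive probability \cite{ZM,OA1}, and it implies ballisticity \cite{OA2}. Our proofs use neither fact. Under mere ellipticity the speed can be zero. Some integrability is nevertheless automatic. The first estimate below is a known argument of Zerner, see \cite[Section 3.2]{Zei}.

\begin{lemma}\label{lem.moments}
Under Hypotheses \ref{h.iid} and \ref{h.trans},
\[
\Eh[\ell(Y_1)]<\infty,\qquad \Eh\log(1+|Y_1|)<\infty,\qquad \Eh\log(1+|Y_n|)=o(n).
\]
\end{lemma}

\begin{proof}
Put $W=\ell(Y_1)$. For $j\geq1$, let $T_j$ be the first time at which $\ell(X_n)\geq jL$. Under $P_e$ it is a record with level in $[jL,(j+1)L)$, and it is a regeneration time with probability $\delta$. Suppose that $\Eh W=\infty$. Then $\ell(Y_k)/k\to\infty$ almost surely, so the proportion of regeneration times among $T_1,\dots,T_n$ tends to $0$. This proportion has mean $\delta$, which contradicts bounded convergence.

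Call \emph{lines} the cosets $x\langle s_0\rangle$. Let $0=\sigma_1<\sigma_2<\dots$ be the times at which the walk enters a line not visited before. Let $N$ be the number of lines visited up to time $\tau_1$. Fix $m\geq1$, and let $G_i$ be the event that $\sigma_i<\infty$ and that the $m$ steps following $\sigma_i$ all equal $s_0$. Put $c=\mathbb E[\omega_e(s_0)]>0$.

Before time $\sigma_i$ the walk has taken no step from the $i$-th line. So under $P_e$, given the path up to $\sigma_i$, the event $G_i$ has probability $c^m$. Whether it occurs is known at time $\sigma_{i+1}$. Therefore
\[
P_e\big(\sigma_{j+1}<\infty,\ G_1^c\cap\dots\cap G_j^c\big)\leq(1-c^m)^j .
\]
The time $\tau_1$ is the first at which the level is at least $W$. On $D\cap\{W\leq mL\}\cap G_i$ we thus have $\tau_1\leq\sigma_i+m<\sigma_{i+1}$, that is, $N\leq i$. Taking $j=\lfloor(2/c)^m\rfloor$ gives
\[
P_e\big(D,\ N>(2/c)^m\big)\leq P_e(D,\ W>mL)+e^{1-2^m}.
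\]
The right side is summable in $m$, so $\Eh\log N<\infty$. On $D$, the path up to $\tau_1$ has its levels in $[0,W]$, and each line has at most $W/L+1$ sites with such a level. Hence $|Y_1|\leq N(W/L+1)$, which proves the second estimate.

Finally, let $\xi_k=Y_{k-1}^{-1}Y_k$. Then
\[
\log(1+|Y_n|)\leq\log n+\max_{k\leq n}\log(1+|\xi_k|),
\]
and the maximum of $n$ i.i.d.\ non-negative integrable variables has mean $o(n)$.
\end{proof}

\subsubsection{On the entropy condition}

One might hope to deduce Theorem A directly from the Choquet--Deny theorem for $\mu$. The following example, with unbounded steps, shows that a trivial annealed boundary does not in itself give a trivial quenched one.

For $x\in\Z^2$ and $k\geq1$, let $U_{x,k}$ be independent and uniform on $\{1,\dots,N_k\}$, where $N_k=2^kk^{2k+1}$. These variables form the environment. Let $\kappa_1,\kappa_2,\dots$ be i.i.d., independent of it, with $P(\kappa_1\geq k)=k^{-1/2}$. Set
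\[
X_0=0,\qquad X_n=X_{n-1}+(1,U_{X_{n-1},\kappa_n}).
\]
Every positive time is a regeneration time. Under the annealed law $X$ is a random walk on $\Z^2$, so $\Inv$ is trivial by the Hewitt--Savage law. Its step has infinite entropy. As in the heavy-tailed constructions of \cite{FHTV}, the largest step carries information about the beginning of the path.

\begin{prop}
For almost every environment, $\Inv$ is not trivial under the quenched law of this walk.
\end{prop}

\begin{proof}
Given the environment, each sequence $(k_i)$ of positive integers determines a path from $0$. Let $\mathcal A_a$ be the set of sequences with $k_1=a$ and $\max_{i\leq n}k_i\geq n$ for all $n$. Since $\sum_n(1-n^{-1/2})^{n-1}<\infty$, the sequence $(\kappa_i)$ belongs to $\mathcal A_a$ with positive probability when $a$ is large.

Take two words of length $n$ with different first letters, and let $k$ be the largest letter occurring in them. Until their paths meet, they use distinct variables $U$. They therefore first meet at time $n$ with probability at most $1/N_k$. For prefixes of sequences in $\mathcal A_a$ and $\mathcal A_{a+1}$ we have $k\geq\max(a,n)$. So the probability that some path of the first family meets some path of the second after time $0$ is at most
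\[
\sum_{k\geq a}\frac{k\cdot k^{2k}}{N_k}=2^{1-a}.
\]
Almost surely, for $a$ large, the two families thus visit disjoint sets of sites after time $0$. The events of staying eventually in the first set, and in the second, are invariant and disjoint. Both have positive quenched probability.
\end{proof}

\section{Proof of the main result}\label{sec.proof}

\subsection{The walk confined to a half-space}

We first describe the invariant variables on the event $D$.

\begin{theo}\label{theo.half}
Assume Hypotheses \ref{h.iid} to \ref{h.ent}. For almost every $\omega$ the following holds. For every $y\in\Gamma$ and every bounded invariant variable $Z$, there is a Borel function $F_y$ such that
\[
P_y^\omega\big(D,\ Z\neq F_y(b)\big)=0 .
\]
\end{theo}

\begin{proof}
By translation invariance and the equivariance of $b$, we may take $y=e$. There is nothing to prove when $P_e^\omega(D)=0$. Under $\Ph$, the law of $\omega^{(0)}$ has density $P_e^\omega(D)/\delta$ with respect to the product measure. Given $\omega^{(0)}$, the path has law $\Ph^\omega:=P_e^\omega(\cdot\mid D)$. It is therefore enough to consider $\Ph$-almost every $\omega^{(0)}$.

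Put $\mathcal G=\sigma(\omega^{(0)},b)$ and
\[
a=H(Y_1\mid\mathcal G)<\infty,\qquad a_j=H(Y_1\mid\mathcal G,Y_j).
\]
We claim that, for $0\leq k<n$,
\begin{equation}\label{eq.stat}
H(Y_{k+1}\mid Y_1,\dots,Y_k,\mathcal G)=a,\qquad
H(Y_{k+1}\mid Y_1,\dots,Y_k,\mathcal G,Y_n)=a_{n-k}.
\end{equation}
Let $Y'_j=Y_k^{-1}Y_{k+j}$ and $b'=Y_k^{-1}b$. These are the regeneration points and the boundary value of $X^{(k)}$. Since $Y_k$ is among the conditioning variables, we may replace $(Y_{k+1},Y_n,b)$ by $(Y_1',Y'_{n-k},b')$ in \eqref{eq.stat}.

As $Y_k\Gamma^+\subset\Gamma^+$, the variable $\omega^{(k)}$ is a function of $(\omega^{(0)},Y_k)$. By the first part of Lemma \ref{lem.renewal}, $X^{(k)}$ is conditionally independent of $(\omega^{(0)},Y_1,\dots,Y_k)$ given $\omega^{(k)}$. The two entropies in \eqref{eq.stat} are thus equal to
\[
H(Y'_1\mid\omega^{(k)},b')\qquad\text{and}\qquad H(Y'_1\mid\omega^{(k)},b',Y'_{n-k}).
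\]
The second part of Lemma \ref{lem.renewal} now proves the claim.

By the chain rule, for $1\leq m\leq n$,
\begin{equation}\label{eq.info}
I_{m,n}:=I(Y_1,\dots,Y_m\,;\,Y_n\mid\mathcal G)=\sum_{j=n-m+1}^{n}(a-a_j).
\end{equation}
Taking $m=n$ and using Hypothesis \ref{h.ent}, we obtain
\begin{equation}\label{eq.cesaro}
\sum_{j=1}^n(a-a_j)=H(Y_n\mid\mathcal G)\leq H(Y_n\mid b)=o(n).
\end{equation}
This inequality is the step that passes from the annealed to the quenched law.

Given $(\omega^{(0)},Y_n)$, the path $\theta^{\tau_n}X$ is independent of $(Y_1,\dots,Y_n)$, again by Lemma \ref{lem.renewal}. Both $b$ and $Y_n$ are functions of this path. Hence
\[
I_{m,n}=I(Y_1,\dots,Y_m\,;\,\theta^{\tau_n}X\mid\mathcal G)=\Eh\big[I^\omega_{m,n}\big],
\]
where $I^\omega_{m,n}$ is the information $I(Y_1,\dots,Y_m\,;\,\theta^{\tau_n}X\mid b)$ computed under $\Ph^\omega$. Since $\theta^{\tau_{n+1}}X$ is a function of $\theta^{\tau_n}X$, the quantity $I^\omega_{m,n}$ is non-increasing in $n$.

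In particular, $a-a_n=I_{1,n}$ is non-negative and non-increasing, so it tends to $0$ by \eqref{eq.cesaro}. By \eqref{eq.info}, $I_{m,n}\to0$ for each fixed $m$. Monotonicity then gives, for almost every $\omega^{(0)}$,
\[
\lim_{n\to\infty}I^\omega_{m,n}=0\qquad\text{for all }m .
\]

Fix such an environment, and only now choose a bounded invariant variable $Z$. It is a function of $\theta^{\tau_n}X$ for every $n$. Under $\Ph^\omega$ it is therefore conditionally independent of $(Y_1,\dots,Y_m)$ given $b$, for every $m$, and hence of the whole sequence $(Y_k)$. On the other hand, \eqref{eq.corr} shows that $Z=\lim_kh(Y_k)$ is almost surely a function of this sequence. So $Z$ is conditionally independent of itself given $b$, which means that it is almost surely a Borel function of $b$.
\end{proof}

\subsection{Removing the confinement}

The functions $F_y$ may depend on $y$. To compare them, we must know in which component of each half-space the walk ends up. Let $C(y)$ be the set of sites that can be joined to $y$ by a path of the Cayley graph inside $y\Gamma^+$. Consider the invariant events
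\[
K_y=\{X_n\in C(y)\text{ for all large }n\},\qquad y\in\Gamma .
\]

\begin{theo}\label{theo.full}
Assume Hypotheses \ref{h.iid} to \ref{h.ent}. For almost every $\omega$, the sigma fields
\[
\Inv\qquad\text{and}\qquad\sigma(b)\vee\sigma(K_y,\ y\in\Gamma)
\]
coincide up to sets that are $P_x^\omega$-negligible for every $x$. If $\Gamma^+$ spans a connected subgraph of the Cayley graph, the events $K_y$ can be omitted.
\end{theo}

\begin{proof}
Fix an elliptic environment that satisfies the conclusion of Theorem \ref{theo.half} and such that $P_x^\omega(\mathcal R)=1$ for all $x$. Let $Z$ be bounded and invariant. We show that
\begin{equation}\label{eq.glue}
P_x^\omega\big(K_y,\ Z\neq F_y(b)\big)=0\qquad\text{for all }x,y\in\Gamma .
\end{equation}
Suppose not. The event $\{Z\neq F_y(b)\}$ is invariant. By the Markov property at a suitable deterministic time, there is $z\in C(y)$ with
\[
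P_z^\omega\big(X_n\in y\Gamma^+\text{ for all }n,\ Z\neq F_y(b)\big)>0 .
\]
Choose a path from $y$ to $z$ inside $y\Gamma^+$. By ellipticity, the walk from $y$ begins with this path with positive probability. Concatenating, we find $P_y^\omega(D,\ Z\neq F_y(b))>0$, contrary to Theorem \ref{theo.half}.

Almost every path belongs to some $K_y$: take for $y$ a point of the path at which $\ell$ is minimal. Enumerate $\Gamma$, and let $y_*$ be the first $y$ for which $K_y$ occurs. By \eqref{eq.glue}, $Z=F_{y_*}(b)$ almost surely under every $P_x^\omega$. This gives one inclusion, and the other is clear. If $\Gamma^+$ is connected, then $C(y)=y\Gamma^+$ and every $K_y$ is almost sure.
\end{proof}

\subsection{Comparison with the regeneration walk}

We fix a concrete model of the Poisson boundary of $(\Gamma,\mu)$. Choose a countable family $\mathcal D$ of bounded $\mu$-harmonic functions whose limits along the $\mu$-walk generate its invariant sigma field, up to sets negligible for every starting point. Define
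\[
\bnd(X)=\Big(\limsup_{k\to\infty}f(gY_k)\Big)_{g\in\Gamma,\ f\in\mathcal D}.
\]
This is a boundary map, with $\Gamma$ acting by permutation of the coordinates. It does not depend on the realization of the environment.

When $H(\mu)<\infty$, let $h(\mu)=\lim_nH(\mu^{*n})/n$ be the asymptotic entropy. We use the classical identity
\begin{equation}\label{eq.KV}
I(Y_1,\dots,Y_n\,;\,\bnd)=I(Y_n\,;\,\bnd)=n\,h(\mu),
\end{equation}
valid for every random walk of finite entropy started at $e$, see \cite{Der,KV,K00}.

\begin{theo}\label{theo.mu}
Assume Hypotheses \ref{h.iid} and \ref{h.trans}, and suppose that $H(\mu)<\infty$. This last condition holds if $\liminf\ell(X_n)/n>0$ almost surely.
\begin{enumerate}
\item For almost every $\omega$, the bounded $\omega$-harmonic functions are exactly the functions $x\mapsto E_x^\omega[F(\bnd)]$ with $F$ bounded and Borel.
\item If $h(\mu)=0$, they are almost surely all constant. If $h(\mu)>0$, there is almost surely a non-constant one.
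\end{enumerate}
\end{theo}

\begin{proof}
Suppose that $\liminf\ell(X_n)/n>0$. Under $\Ph$ we have $\tau_k/k\to\Eh\tau_1$, while $\ell(Y_k)/k$ has a finite limit by Lemma \ref{lem.moments}. Hence $\Eh|Y_1|\leq\Eh\tau_1<\infty$. Then \eqref{eq.gibbs}, with $q(g)$ proportional to $(2|S|)^{-|g|}$, gives $H(\mu)<\infty$.

By \eqref{eq.KV}, $H(Y_n\mid\bnd)=H(\mu^{*n})-nh(\mu)=o(n)$. So Theorem \ref{theo.full} applies to $b=\bnd$. Since $\ell(X_n)\to+\infty$, the event $K_y$ almost surely equals $\{Y_k\in C(y)\text{ for all large }k\}$. This is an invariant event of the $\mu$-walk. There is thus a Borel set $B_y$ such that $K_y=\{\bnd\in B_y\}$ almost surely under every $P_x$. There are only countably many pairs $(x,y)$, so for almost every $\omega$ all these identities hold under $P_x^\omega$. This proves the first assertion.

Next, the support of $\mu$ generates $\Gamma$ as a group. Indeed, for $s\in S$, the path from $e$ with steps $s_0,s,s_0,s_0$ stays in $\Gamma^+$ and ends with a record. So does the path with the single step $s_0$. By \eqref{eq.split}, both $s_0ss_0^2$ and $s_0$ are products of elements of the support.

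If $h(\mu)=0$, then \eqref{eq.KV} shows that $\bnd$ is $\Ph$-almost surely equal to a constant $b_0$. By equivariance, $b_0$ is fixed by the support of $\mu$, hence by $\Gamma$. Under every $P_x$ we then have $\bnd=Y_1b_0=b_0$, and the first assertion gives the Liouville property.

Conversely, consider the event that the law of $\bnd$ under $P_x^\omega$ does not depend on $x$. It is translation invariant, so it has probability $0$ or $1$. Suppose that it has probability $1$. Then the law $\lambda$ of $\bnd$ under $P_x$ does not depend on $x$, and is therefore $\Gamma$-invariant.

The law $\nu$ of $\bnd$ under $\Ph$ satisfies $\nu\leq\lambda/\delta$ and $\nu=\sum_g\mu(g)\,g\nu$. Its density is thus an average of its own translates, which all have the same norm in $L^2(\lambda)$. By strict convexity, $g\nu=\nu$ for every $g$ in the support of $\mu$. So $\bnd$ is independent of $Y_1$, and $h(\mu)=0$ by \eqref{eq.KV}.
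\end{proof}

\begin{remark}
The theorem identifies a generator of the quenched invariant sigma field. It does not assert that the quenched law of $\bnd$ is absolutely continuous with respect to the annealed one.
\end{remark}

\section{Examples of application}

In both examples below, Lemma \ref{lem.moments} makes the entropy condition automatic. Nothing is assumed beyond Hypotheses \ref{h.iid} and \ref{h.trans}.

\subsection{Euclidean lattices and groups of polynomial growth}\label{sec.poly}

\begin{theo}\label{theo.poly}
Let $\Gamma$ have polynomial growth, for instance $\Gamma=\Z^d$, and assume Hypotheses \ref{h.iid} and \ref{h.trans}. Then for almost every $\omega$, every bounded $\omega$-harmonic function is constant.
\end{theo}

\begin{proof}
For $r$ large, the function $(1+|g|)^{-r}$ is summable on $\Gamma$. By \eqref{eq.gibbs},
\[
H(Y_n)\leq C+r\,\Eh\log(1+|Y_n|).
\]
By Lemma \ref{lem.moments}, the right side is finite and $o(n)$. So Hypothesis \ref{h.ent} holds for a constant map $b$. By Theorem \ref{theo.full}, it remains to check that $\Gamma^+$ is connected.

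If $\Gamma$ is abelian, write $g\in\Gamma^+$ as a word in $S$ and move the letters with $\ell(s)\geq0$ to the front. The resulting path from $e$ to $g$ stays in $\Gamma^+$.

In general, $\Gamma$ is virtually nilpotent \cite{Gro}, so its commutator subgroup is finitely generated. By a theorem of Bieri, Neumann and Strebel \cite{BNS,Str}, in a finitely generated group with finitely generated commutator subgroup, the set $\{\ell\geq0\}$ spans a connected subgraph of every Cayley graph, for every non-zero homomorphism $\ell$.
\end{proof}

The second half of Theorem A concerns the tail sigma field, which is a priori larger than the invariant one.

\begin{prop}\label{prop.coupling}
Let $\Gamma=\Z^d$ with its standard generators, and assume Hypotheses \ref{h.iid} and \ref{h.trans}. For almost every $\omega$ and all $x,y$ at even distance,
\[
\big\|P_x^\omega(X_n\in\cdot)-P_y^\omega(X_n\in\cdot)\big\|_{TV}\longrightarrow0 .
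\]
\end{prop}

\begin{proof}
Given the path up to a record, the next two steps are $s_0$ and $-s_0$ with annealed probability $\mathbb E[\omega_0(s_0)]\,\mathbb E[\omega_0(-s_0)]>0$. By L\'evy's zero--one law, $X_{n+2}=X_n$ infinitely often almost surely. Fix a Liouville environment in which this holds from every starting point.

By the Markov property and backward martingale convergence, the distance in the statement tends to the total variation distance between $P_x^\omega$ and $P_y^\omega$ on the tail sigma field. Let $A\subset\Gamma^{\N}$ be a tail event. Write $A=\theta^{-n}A_n$ and put $u_n(z)=P_z^\omega(A_n)$, so that
\[
u_n(z)=\sum_s\omega_z(s)\,u_{n+1}(z+s).
\]
Fix $m$ and $z$. Under $P_z^\omega$, both $M_n=u_{m+n}(X_n)$ and $M'_n=u_{m+n+2}(X_n)$ are bounded martingales. Whenever $X_{n+2}=X_n$ we have $M_{n+2}=M'_n$. Their limits therefore agree, and $u_m(z)=u_{m+2}(z)$.

It follows that the function equal to $u_0$ on sites with the parity of $x$, and to $u_1$ on the other sites, is bounded and harmonic. It is constant by Theorem \ref{theo.poly}. Hence $P_x^\omega(A)=P_y^\omega(A)$.
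\end{proof}

\begin{remark}
Theorem A applies to every Dirichlet environment on $\Z^d$ with non-zero mean drift, since these walks are directionally transient \cite{Tou}. This includes the weights for which the speed is zero.
\end{remark}

\subsection{Lamplighter groups}\label{sec.lamp}

Let $\Gamma=(\Z/2\Z)\wr\Z^d$, $d\geq1$. Its elements are pairs $(\varphi,z)$, where $\varphi:\Z^d\to\Z/2\Z$ has finite support and $z\in\Z^d$. The generators either move $z$ to a neighbour or switch the lamp at $z$. Let $\ell$ be a non-zero linear form in $z$. The environment is indexed by $\Gamma$, so the transition probabilities depend on the lamps as well as on the position.

Under Hypothesis \ref{h.trans}, each lamp is switched finitely many times, and the configuration converges to a limit $\varphi_\infty$. With a cemetery value on sequences for which the limit does not exist, $\varphi_\infty$ is a boundary map. For walks without disorder, the use of cut points to show that it generates the Poisson boundary goes back to James and Peres \cite{JP}. See \cite{LP} for later developments.

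\begin{theo}\label{theo.lamp}
Assume Hypotheses \ref{h.iid} and \ref{h.trans}. For almost every $\omega$, every bounded $\omega$-harmonic function on $\Gamma$ has the form $x\mapsto E_x^\omega[F(\varphi_\infty)]$ with $F$ bounded and Borel.
\end{theo}

\begin{proof}
Work first under $\Ph$, and write $Y_n=(\varphi_n,z_n)$. Before time $\tau_n$, the walk switches only lamps at levels below $\ell(z_n)$. Afterwards it switches only lamps at levels at least $\ell(z_n)$. Hence
\[
\varphi_n=\varphi_\infty\,\ind_{\{\ell<\ell(z_n)\}},
\]
and $Y_n$ is a function of $(\varphi_\infty,z_n)$. Apply \eqref{eq.gibbs} on $\Z^d$ and use $|z_n|\leq|Y_n|$ to get
\[
H(Y_n\mid\varphi_\infty)\leq H(z_n)\leq C+(d+1)\,\Eh\log(1+|Y_n|).
\]
By Lemma \ref{lem.moments}, Hypothesis \ref{h.ent} holds for $b=\varphi_\infty$.

Now let $y=(\psi,z)$. The half-space $\{\ell\geq\ell(z)\}$ of $\Z^d$ is connected. So $C(y)$ consists of the pairs $(\psi',z')$ with $\ell(z')\geq\ell(z)$ and $\psi'=\psi$ on $\{\ell<\ell(z)\}$. Almost surely, from every starting point,
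\[
K_y=\big\{\varphi_\infty=\psi\ \text{ on }\{\ell<\ell(z)\}\big\}.
\]
These events belong to $\sigma(\varphi_\infty)$, and Theorem \ref{theo.full} completes the proof.
\end{proof}

\end{document}
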